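\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{defn}[equation]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\bS}{\mathbf S}
\newcommand{\by}{\mathbf y}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\newcommand{\pmax}{p_{\max}}
\DeclareMathOperator{\Sym}{Sym}
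\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ev}{ev}

\title{Veronese Syzygies in Many Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ein and Lazarsfeld conjectured where each row of the Betti table of the $d$th Veronese embedding of $\PP^n$ begins and ends. We prove their formula for the end of each row, in characteristic zero, for every $d$ and every $n$ above an explicit bound depending on $d$. We also compute the last syzygy module of each row as a sum of Schur functors, and we constrain the shape of every Schur functor in the row.
\end{abstract}

\maketitle

\setcounter{section}{1}

We determine exactly where the rows of the Betti table of a Veronese embedding end, provided that the number of variables is large compared with the degree. In that range, this proves one of the two halves of a conjecture of Ein and Lazarsfeld.

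Our objects are the Veronese modules. Let $U=\CC^{n+1}$ and $S=\Sym U$, and fix $d\geq 2$. For $0\leq b<d$, the sum $\bigoplus_i S_{b+id}$ is a graded module over $\Sym(S_d)$. We write $K_{p,q}(n,b;d)$ for its space of minimal $p$th syzygies of degree $p+q$, whose dimension is the entry in column $p$ and row $q$ of the Betti table. The case $b=0$ is the coordinate ring of $\PP^n$ under the $d$-uple embedding.

Ein and Lazarsfeld \cite{EL12} discovered that the rows of the Betti table of a very positive embedding are almost completely filled with nonzero entries. Erman and Yang \cite{EY} reproduced this behavior with random flag complexes, and asked in which families of ideals a given row fills up. For Veronese modules there is a precise prediction of which entries are nonzero. It rests on the following result of \cite{EL12}, in the form proved in \cite{EEL}; see \cite[\S2]{EL18}.

\begin{theorem}[Ein--Lazarsfeld, Ein--Erman--Lazarsfeld]\label{thm:EL}
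Let $b\geq 0$, $0\leq q\leq n$ and $d\geq b+q+1$. Then $K_{p,q}(n,b;d)\neq 0$ whenever
\begin{equation}\label{eqn:range}
\binom{q+d}{q}-\binom{d-b-1}{q}-q\ \leq\ p\ \leq\ \binom{n+d}{n}-\binom{n+d-q}{n-q}+\binom{n+b}{q+b}-q-1.
\end{equation}
\end{theorem}

\begin{conj}[{\cite[Conjecture 7.5]{EL12}}]\label{conj:EL}
In the situation of Theorem~\ref{thm:EL}, $K_{p,q}(n,b;d)=0$ for all $p$ outside the range \eqref{eqn:range}.
\end{conj}

This is known for $n\leq 2$ (see \cite[\S4.1]{BEGY} for references), for $d=2$ \cite{JPW}, and for the extreme rows $q=0$ and $q=n$ \cite[Remark 6.5]{EL12}. Park \cite{Park} proved that the lower bound has the correct order of growth as $d\to\infty$. For $q=2$ and $b=0$, the lower bound is the conjecture of Ottaviani and Paoletti \cite{OP}; see \cite{BCR,Vu} for partial results. The upper bound seems less well understood. To our knowledge, there was no $d\geq 3$ for which even the length of the linear strand of the Veronese ring was known for infinitely many $n$.

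\medskip

Our main result proves the upper bound, in all rows at once, for every $d$ and all but finitely many $n$.

\begin{theorem}\label{thm:main}
Let $d\geq 2$ and $n\geq 5d^2\binom{d^2+d}{d}^2$. For all $b,q\geq 0$ with $d\geq b+q+1$, we have
\[
K_{p,q}(n,b;d)=0\qquad\text{for}\qquad p>\binom{n+d}{n}-\binom{n+d-q}{n-q}+\binom{n+b}{q+b}-q-1.
\]
\end{theorem}

For instance, the linear strand of the Veronese ring has length exactly $\binom{n+d-1}{n}+n-2$ for these $n$. Together with known lower bounds, this gives all of Conjecture~\ref{conj:EL} for cubic Veronese embeddings in many variables (Corollary~\ref{cor:cubic}). We do not prove the whole conjecture: we have nothing new on the lower bound in \eqref{eqn:range}, or on small $n$.

The hypothesis $d\geq b+q+1$ is not needed in our proof, and the general statement is simplest in terms of $m=qd+b$. We write $K_p(m):=K_{p,q}(n,b;d)$. Green's vanishing theorem \cite[Theorem 3.a.1]{GreenI} handles $m<d-1$, so we assume $m\geq d-1$ and set
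\begin{equation}\label{eqn:notation}
m=r(d-1)+e\ \text{ with }\ 0\leq e\leq d-2,\qquad \gamma:=\binom{m+2d}{d},\qquad h:=\dim S_{d-2}.
\end{equation}

\begin{theorem}[End of a Row]\label{thm:end}
If $n\geq 5d^2\gamma^2$, then $K_p(m)=0$ for all $p$ greater than
\[
\pmax:=\binom{n+d}{d}-\binom{n-r+d}{d}+\binom{n-r+e}{e}-r-1.
\]
\end{theorem}

Next we compute the last entry of the row as a representation of $\GL(U)$. Bruce, Erman, Goldstein, and Yang \cite{BEGY} ask for the Schur decompositions of Veronese syzygies, and point out how few are known.

\begin{theorem}[Last Syzygies]\label{thm:last}
Assume that $n\geq 5d^2\gamma^2$. Let $Y=\CC^{n+1-r}$ and $\ell=\dim\Sym^eY$, and write $\Sym^{\ell-1}(\Sym^{d-e}Y)=\bigoplus_\mu(\bS_\mu Y)^{\oplus c_\mu}$. Then
\[
K_{\pmax}(m)\cong\bigoplus_\mu\big(\bS_{(a^r,\ a'+\mu_1,\ \dots,\ a'+\mu_{n+1-r})}U\big)^{\oplus c_\mu},
\]
where $a^r$ denotes $r$ parts equal to $a$, and
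\[
a=\binom{n+d}{n+1}-1,\qquad a'=\binom{n+d}{n+1}-\binom{n-r+d}{n-r+1}+\binom{n-r+e}{n-r+1}.
\]
In particular, $K_{\pmax}(m)\neq 0$.
\end{theorem}

Both theorems depend on a constraint that applies to every syzygy in the row.

\begin{theorem}[Shapes of Syzygies]\label{thm:shape}
Assume that $n>r$. If $\bS_\lambda U$ occurs in $K_p(m)$, then
\[
\lambda_{r+1}\leq (d+3)\gamma h\qquad\text{and}\qquad |\lambda_1+\dots+\lambda_r-p|\leq (d+3)\gamma^2h.
\]
\end{theorem}

For fixed $d$ and $m$, the row has length about $rn^{d-1}/(d-1)!$, while $h$ has order $n^{d-2}$. So, up to lower order terms, only the first $r$ parts of $\lambda$ can be large, and they add up to $p$. For $d=2$ this reflects the classical fact that $\lambda$ is self-conjugate (Example~\ref{ex:quadrics}).

The geometric meaning of $\pmax$ explains the plan of the proof. If $Z\subseteq\PP^n$ is a hypersurface of degree $d-e$ inside a linear space of codimension $r$, then $\pmax=h^0(\mathcal I_Z(d))-r-1$. The known syzygies at the end of the row are wedge products of equations of such a $Z$. The obstacle to a vanishing theorem is that an arbitrary syzygy does not come with a subscheme. Theorem~\ref{thm:shape} supplies the linear space: a highest weight syzygy near the end of the row must use most of the degree $d$ multiples of the first $r$ variables. Suppose that it leaves out $j$ of them. By evaluating at general points, we show that this makes room for at most $j$ more of the remaining forms. The two changes cancel, and the resulting bound is exact.

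Several of the tools are borrowed. Laplacians were used to prove vanishing by Garland \cite{Garland}, and to compute the homology of chessboard and matching complexes in \cite{FH,DW}. The matching complex corresponds to $d=2$, where the Laplacian can be diagonalized; for general $d$ we only estimate it. Section~\ref{sec:exterior} adapts the criterion for freeness over an exterior algebra from \cite{AAH}, by way of the correspondence of \cite{BGG}. The use of general points extends Green's proof of \cite[Theorem 3.a.1]{GreenI}. Finally, Haase and Zhang \cite{HZ} study the linear strand in multidegrees where one variable has the largest possible exponent, and this is related to the first step in our proof of Theorem~\ref{thm:last}.

Here is an outline. Section~\ref{sec:background} fixes notation. Section~\ref{sec:laplacian} bounds $p$ in terms of $\lambda_1$, and Section~\ref{sec:exterior} uses that bound to study an auxiliary module over an exterior algebra. We prove Theorem~\ref{thm:shape} in Section~\ref{sec:shape}, Theorems~\ref{thm:end} and~\ref{thm:main} in Section~\ref{sec:end}, and Theorem~\ref{thm:last} in Section~\ref{sec:last}. Section~\ref{sec:consequences} collects some consequences.

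\section{Background and Notation}\label{sec:background}

We work over $\CC$, and we fix a basis $x_1,\dots,x_{n+1}$ of $U$. Let $V=S_d$. The space $K_p(m)$ is the middle homology of the Koszul complex
\[
\Wedge^{p+1}V\otimes S_{m-d}\xrightarrow{\ \partial\ }\Wedge^{p}V\otimes S_{m}\xrightarrow{\ \partial\ }\Wedge^{p-1}V\otimes S_{m+d}.
\]
We say that $\Wedge^pV\otimes S_u$ has {\bf residual degree} $u$. When $d$ and $U$ vary, we denote the homology at this term by $K_p(u;d,U)$. It is a polynomial representation of $\GL(U)$. We say that $\lambda$ {\bf occurs} in a representation if the irreducible representation $\bS_\lambda$ is a summand. The conjugate of a partition $\kappa$ is $\kappa'$, so $\kappa$ has $\kappa'_1$ nonzero parts.

\begin{example}\label{ex:quadrics}
If $d=2$, then $r=m$ and $e=0$. By \cite{JPW} (see also \cite{DW}), $K_p(m)$ is the sum of the $\bS_\lambda U$ where $\lambda$ is self-conjugate, has size $2p+m$, and has $m$ boxes on its diagonal. Thus $\lambda_{m+1}\leq m$ and $\lambda_1+\dots+\lambda_m=p+\binom{m+1}{2}$, in agreement with Theorem~\ref{thm:shape}. The largest such partition with at most $n+1$ parts is $((n+1)^m,m^{n+1-m})$, in agreement with Theorem~\ref{thm:last}.
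\end{example}

We use the Cauchy formulas and the following standard facts. See \cite[Chapters 2 and 4]{Weyman} for (1) and (3), and \cite{OV} for (2).

\begin{lemma}\label{lem:standard}
\begin{enumerate}
\item If $\kappa$ and $\pi$ are partitions and $\lambda$ occurs in $\bS_\kappa\otimes\bS_\pi$, then $\kappa_i\leq\lambda_i\leq\kappa_i+|\pi|$ for all $i$.
\item Let $W_\kappa\subseteq W^{\otimes p}$ be the $\bS_\kappa W$-isotypic component. The sum of transpositions $\sum_{i=1}^p(i,p+1)$ preserves $W_\kappa\otimes W$, and its eigenvalues there are contents of boxes that can be added to $\kappa$. In particular, they are at least $-\kappa'_1$.
\item (Bott) Let $\dim X=s$, and let $\mathcal K$ be the kernel of $X\otimes\cO\to\cO(1)$ on $\PP(X)$. Each nonzero cohomology group of $\cO(k)\otimes\bS_\alpha\mathcal K$ is some $\bS_\kappa X$, where $\kappa+\rho$ is a permutation of $(k,\alpha)+\rho$ and $\rho=(s-1,\dots,1,0)$. In particular, $\kappa_s\leq k+s-1$.
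\end{enumerate}
\end{lemma}

Except in Section~\ref{sec:laplacian}, we keep the notation \eqref{eqn:notation} and assume that $n>r$. We will repeatedly use the inequalities
\[
r\leq m,\qquad \gamma\geq\max\left\{m+2d,\ \tbinom{m+2}{2},\ d+4\right\},\qquad \gamma\geq\tbinom{u+d}{d}\ \text{ for }0\leq u\leq m+d.
\]

\begin{defn}\label{defn:split}
Fix $s\in\{r,r+1\}$. Write $U=X\oplus Y$, where $X$ is spanned by $x_1,\dots,x_s$ and $Y$ by the other variables. Let $T=\Sym Y$ and $B=T_{d-1}$. Then $S=\Sym X\otimes T$ and $V=V_0\oplus V_1\oplus V_2$, where
\[
V_0=T_d,\qquad V_1=X\otimes B,\qquad V_2=\bigoplus_{i\geq 2}\Sym^iX\otimes T_{d-i}.
\]
Accordingly, $\partial=\partial_0+\partial_1+\partial_2$. The {\bf $X$-degree} of a weight vector is its total degree in $x_1,\dots,x_s$. Each $\partial_i$ commutes with $\GL(X)\times\GL(Y)$, and so preserves $X$-degree.
\end{defn}

The space $V_2$ is small. It is a quotient of $\Sym^2X\otimes S_{d-2}$, so
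\begin{equation}\label{eqn:V2}
\dim V_2\leq\gamma h,\qquad\text{and all $X$-degrees in $\Wedge V_2$ are at most $d\gamma h$.}
\end{equation}

\begin{remark}\label{rmk:filter}
Fix $i\in\{0,1\}$, and filter the Koszul complex by the number of exterior factors from the two summands of $V$ other than $V_i$. This gives a $\GL(X)\times\GL(Y)$-equivariant spectral sequence converging to the Koszul homology. Its first page is the homology of $\partial_i$, and the differential on that page is induced by $\partial-\partial_i$. In particular, every irreducible summand of $K_p(m)$ also occurs in the homology of $\partial_i$ at $\Wedge^pV\otimes S_m$.
\end{remark}

\section{Laplacian Bound}\label{sec:laplacian}

In this section we show that a syzygy far along a row must have a large first part. Here $d\geq 1$, $u\geq 0$ and $U\neq 0$ are arbitrary.

\begin{prop}[Laplacian Bound]\label{prop:laplacian}
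Suppose that $\lambda$ occurs in $K_p(u;d,U)$.
\begin{enumerate}
\item We have $p\leq\binom{u+d}{d}\dim S_{d-1}$.
\item If $d\geq 2$, then $p\leq\binom{u+d}{d}\max\{\lambda_1,\dim S_{d-2}\}$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $p\geq 1$. Choose a Hermitian inner product on $U$. Divide the tensor positions of $U^{\otimes(pd+u)}$ into blocks $\cB_1,\dots,\cB_p$ of size $d$ and one block $\cR$ of size $u$. We identify $\Wedge^pS_d\otimes S_u$ with the space of tensors that are symmetric within each block and change sign when two of the $\cB_i$ are interchanged. Up to a nonzero scalar, $\partial$ is then the symmetrizer of $\cB_p\cup\cR$. The cycles orthogonal to all boundaries form a representation isomorphic to $K_p(u;d,U)$. Let $z$ be a unit vector in its $\lambda$-isotypic component.

For $0\leq j\leq\min(d,u)$, let $\tau_j^{(i)}$ interchange the first $j$ positions of $\cB_i$ with the first $j$ positions of $\cR$. The real number $t_j:=\langle\tau_j^{(i)}z,z\rangle$ does not depend on $i$, and $t_0=1$. Setting $J_j:=\sum_{i=1}^p\tau_j^{(i)}$, we have $pt_j=\langle J_jz,z\rangle$.

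We first use that $z$ is a cycle. In the symmetric group on $\cB_p\cup\cR$, the $\tau_j^{(p)}$ represent the double cosets of $\mathfrak S_d\times\mathfrak S_u$, and the $j$th double coset consists of $\binom dj\binom uj$ cosets. Since $z$ is fixed by $\mathfrak S_d\times\mathfrak S_u$ and killed by the symmetrizer, we get $\sum_j\binom dj\binom ujt_j=0$. Thus
\begin{equation}\label{eqn:cycle}
p=-\sum_{j=1}^{\min(d,u)}\binom dj\binom uj\,pt_j.
\end{equation}
Since $\sum_j\binom dj\binom uj=\binom{u+d}{d}$, it suffices to bound each $pt_j$ from below.

Suppose that $j=d\leq u$. Regard the first $d$ positions of $\cR$ as a block $\cB_{p+1}$. Then $z':=z-J_dz$ is alternating in all $p+1$ blocks, so it lies in $\Wedge^{p+1}S_d\otimes S_{u-d}$. Its symmetrization over $\cR$ is a boundary. As $z$ is symmetric in $\cR$ and orthogonal to the boundaries, we have $\langle z',z\rangle=0$. Hence $pt_d=1>0$.

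Now suppose that $1\leq j\leq d-1$, and let $W=S_j$. The first $j$ positions of $\cB_1,\dots,\cB_p,\cR$ exhibit $z$ as an element of $W^{\otimes p}\otimes W$ tensored with a power of $U$. The operator $J_j$ acts as $\sum_i(i,p+1)$ on $W^{\otimes p}\otimes W$. Write $z=\sum_\kappa z_\kappa$ according to the orthogonal decomposition $W^{\otimes p}=\bigoplus W_\kappa$. Lemma~\ref{lem:standard}(2) gives
\begin{equation}\label{eqn:JM}
pt_j\geq-\max\{\kappa'_1: z_\kappa\neq 0\}\geq-\dim S_j.
\end{equation}
This proves (1).

For (2), we improve \eqref{eqn:JM} when $j=d-1$. In this case the $p$ blocks contribute the factor
\[
\Wedge^p(W\otimes U)=\bigoplus_\kappa\bS_\kappa W\otimes\bS_{\kappa'}U.
\]
So $z_\kappa$ lies in the tensor product of $\bS_{\kappa'}U$ with a polynomial representation of $\GL(U)$. The projection $z\mapsto z_\kappa$ commutes with $\GL(U)$, so $z_\kappa$ is $\lambda$-isotypic. If $z_\kappa\neq 0$, then Lemma~\ref{lem:standard}(1) gives $\kappa'_1\leq\lambda_1$. Thus $pt_{d-1}\geq-\lambda_1$. For $1\leq j\leq d-2$ we have $pt_j\geq-\dim S_{d-2}$ by \eqref{eqn:JM}, and (2) follows from \eqref{eqn:cycle}.
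\end{proof}

\section{Freeness over an Exterior Algebra}\label{sec:exterior}

In this section we study the homology of $\partial_1$. Let $F=\Wedge V_1\otimes T$, graded by $F_u=\Wedge V_1\otimes T_u$. Each $\xi\in X^*$ gives a linear map $\xi\otimes 1\colon V_1\to B\subseteq T$, and hence a Koszul differential $D_\xi\colon F_u\to F_{u+d-1}$. These operators make $F$ a graded module over $A:=\Wedge X^*$, where $X^*$ is placed in degree $d-1$. Let $\xi_1,\dots,\xi_s$ be the basis dual to $x_1,\dots,x_s$, and set
\[
D:=D_{\xi_1}\cdots D_{\xi_s}.
\]
On $\Wedge V_1\otimes S=\Sym X\otimes F$, we have $\partial_1=\sum_ix_i\otimes D_{\xi_i}$. Let $H^t_u$ be its homology at $\Sym^tX\otimes F_u$, which has residual degree $t+u$. The homology of $\partial_1$ on the full Koszul complex is
\begin{equation}\label{eqn:firstpage}
\Wedge V_0\otimes\Wedge V_2\otimes\bigoplus_{t,u}H^t_u.
\end{equation}

The Cartan resolution of $\CC$ over $A$, whose $t$th term is $A\otimes(\Sym^tX)^*$, identifies $\bigoplus_uH^t_u$ with $\Ext^t_A(\CC,F)$. If $F$ were free, then $H^t$ would vanish for $t\geq1$ and $H^0$ would equal $D(F)$. We show that in low degrees this can only fail in representations whose last part is small.

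\begin{prop}\label{prop:free}
Let $0\leq u\leq m+d$. Suppose that $\bS_\kappa X$ occurs in
\begin{enumerate}
\item $H^t_u$ for some $1\leq t\leq m+d$, or in
\item $H^0_u/D(F_{u-s(d-1)})$.
\end{enumerate}
Then $\kappa_s\leq 3\gamma h$.
\end{prop}

\begin{proof}
For (1), consider the complex of homogeneous vector bundles on $\PP(X)=\PP^{s-1}$ with terms
\[
\cF^k=F_{u+(k-t)(d-1)}\otimes\cO(k),\qquad k\in\mathbb Z,
\]
and differential $\sum_ix_i\otimes D_{\xi_i}$. It is bounded below. If $s\geq2$, then $H^c(\cF^k)$ is nonzero only when $c=0$ and $k\geq 0$, or when $c=s-1$ and $k\leq-s$. The terms of the second kind have total degree at most $-1$. Since $t\geq 1$, the hypercohomology $\mathbb H^t(\cF^\bullet)$ is therefore $H^t_u$. The same conclusion is clear if $s=1$. By the other hypercohomology spectral sequence, $\kappa$ occurs in $H^c(\cH^{t-c})$ for some $c\geq 0$, where $\cH^k$ denotes the homology sheaf at $\cF^k$.

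The maps in $\cF^\bullet$ have constant rank, so $\cH^{t-c}$ is a homogeneous vector bundle whose fibers are computed by the fiber complexes. Consider the point defined by $\xi_1$. The fiber of $\cO(1)$ there has the weight of $x_1$, and the differential is $D_{\xi_1}$. With $u'=u-c(d-1)$, the homology of $D_{\xi_1}$ at $F_{u'}$ is
\[
\bigoplus_iK_i(u';d-1,Y)\otimes\Wedge(x_2B\oplus\dots\oplus x_sB),
\]
and the $i$th summand has degree $i$ in $x_1$. Proposition~\ref{prop:laplacian}(1), applied in degree $d-1$, shows that this summand vanishes unless $i\leq\binom{u'+d-1}{d-1}\dim T_{d-2}\leq\gamma h$. Hence $\cH^{t-c}$ has a filtration whose quotients have the form $\cO(k)\otimes\bS_\alpha\mathcal K$ with $k\leq\gamma h+t$. By Lemma~\ref{lem:standard}(3),
\[
\kappa_s\leq\gamma h+t+s-1\leq\gamma h+(m+d)+m\leq3\gamma h.
\]

For (2), let $\Sigma=\Wedge^sX^*$ be the socle of $A$, and consider the exact sequence
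\[
\Hom_A(A,F)\to\Hom_A(\Sigma,F)\to\Ext^1_A(A/\Sigma,F).
\]
The middle term is $\det X\otimes H^0$, and the image of the first map is $\det X\otimes D(F)$. The module $A/\Sigma$ has a $\GL(X)$-stable filtration with quotients $\Wedge^kX^*$ for $0\leq k<s$. An element of $H^0_u$ gives a homomorphism of degree $u-s(d-1)$, and in that degree we have
\[
\Ext^1_A(\Wedge^kX^*,F)=\Wedge^kX\otimes H^1_{u-(s-k-1)(d-1)}.
\]
So $\kappa$ occurs in $\Wedge^{s-k}X^*\otimes H^1_{u'}$ for some $k$ and some $u'\leq u$. By Pieri's rule, tensoring with $\Wedge^{s-k}X^*$ does not increase any part of a highest weight. Thus (2) follows from (1).
\end{proof}

\section{Shapes of Veronese Syzygies}\label{sec:shape}

We now combine the last two sections. Proposition~\ref{prop:free} says that each large part of $\lambda$ uses up $d-1$ of the residual degree, so there are at most $r$ of them. Proposition~\ref{prop:laplacian} says that the remaining variables contribute little to $p$.

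\begin{proof}[Proof of Theorem~\ref{thm:shape}]
First take $s=r+1$ in Definition~\ref{defn:split}. A highest weight vector of $\bS_\lambda U$ generates a copy of $\bS_{(\lambda_1,\dots,\lambda_s)}X$. By Remark~\ref{rmk:filter} and \eqref{eqn:firstpage}, this occurs in $\Wedge V_2\otimes H^t_u$ for some $t+u=m$. Since $m<s(d-1)$, we have $F_{u-s(d-1)}=0$. So every $\kappa$ that occurs in $H^t_u$ satisfies $\kappa_s\leq 3\gamma h$, by Proposition~\ref{prop:free}. Now \eqref{eqn:V2} and Lemma~\ref{lem:standard}(1) give
\[
\lambda_{r+1}\leq 3\gamma h+d\gamma h=(d+3)\gamma h.
\]

Next take $s=r$, and let $\delta=\lambda_1+\dots+\lambda_r$. The highest weight vector has $X$-degree $\delta$, and it generates a copy of $\bS_{\bar\lambda}Y$, where $\bar\lambda=(\lambda_{r+1},\dots,\lambda_{n+1})$. We apply Remark~\ref{rmk:filter} to $\partial_0$. It shows that $\bar\lambda$ occurs in the part of $X$-degree $\delta$ of some
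\[
K_k(m-t;d,Y)\otimes\Wedge^iV_1\otimes\Wedge^{i_2}V_2\otimes\Sym^tX,\qquad k+i+i_2=p,\quad 0\leq t\leq m.
\]
All of these factors are polynomial representations of $\GL(Y)$. By Lemma~\ref{lem:standard}(1), some $\mu$ with $\mu_1\leq\lambda_{r+1}$ occurs in $K_k(m-t;d,Y)$. Proposition~\ref{prop:laplacian}(2) then yields
\[
k\leq\gamma\max\{\lambda_{r+1},h\}\leq(d+3)\gamma^2h.
\]
We also have $\delta=i+\delta_2+t$, where $\delta_2$ is an $X$-degree in $\Wedge^{i_2}V_2$, so that $i_2\leq\delta_2\leq d\gamma h$. Therefore $p-\delta\leq k\leq(d+3)\gamma^2h$ and $\delta-p\leq d\gamma h+m\leq(d+3)\gamma^2h$.
\end{proof}

\section{Ein--Lazarsfeld Vanishing at the End of a Row}\label{sec:end}

In this section and the next, we take $s=r$ and assume that $n\geq5d^2\gamma^2$. Set
\[
N:=\dim B,\qquad\ell:=\dim T_e,\qquad\Omega:=3d\gamma^2h.
\]
Thus $\dim V_1=rN$, $\ell\leq h$, and
\begin{equation}\label{eqn:pmax}
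\pmax=rN+\dim V_2+\ell-r-1.
\end{equation}
The hypothesis on $n$ ensures that $N$ dominates our error terms. Indeed, writing $\nu=n+1$, we have
\[
\frac Nh=\frac{\nu-r+d-2}{d-1}\prod_{k=0}^{d-3}\frac{\nu-r+k}{\nu+k}\geq\frac{\nu}{d-1}\Big(1-\frac r\nu\Big)^{d-1}\geq\frac{\nu-m}{d}\geq4d\gamma^2,
\]
and so
\begin{equation}\label{eqn:N}
N\geq\Omega+\gamma^2h.
\end{equation}

\begin{defn}
An $X$-degree $\delta$ is {\bf high} if $\delta\geq rN-r-(d+3)\gamma^2h$.
\end{defn}

Since $\pmax\geq rN-r$, Theorem~\ref{thm:shape} shows that for $p\geq\pmax$, every highest weight vector of $K_p(m)$ has high $X$-degree. In those degrees, the homology of $\partial_1$ is simple to describe.

\begin{lemma}\label{lem:high}
In high $X$-degrees and in residual degree $u\leq m+d$, the homology \eqref{eqn:firstpage} of $\partial_1$ agrees with
\[
\bigoplus_{0\leq j\leq\Omega}\Wedge V_0\otimes\Wedge V_2\otimes D\big(\Wedge^{rN-j}V_1\otimes T_{u-r(d-1)}\big).
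\]
\end{lemma}

\begin{proof}
The space $H^t_{u-t}$ is graded by the number $i$ of exterior factors from $V_1$. By \eqref{eqn:V2}, its $i$th piece can contribute to a high $X$-degree only if
\[
i\geq rN-r-(d+3)\gamma^2h-d\gamma h-(m+d)\geq rN-(d+4)\gamma^2h\geq rN-\Omega.
\]
Since $V_1=x_1B\oplus\dots\oplus x_rB$, each coordinate of each $\GL(X)$-weight of $\Wedge^iV_1$ is at least $i-(r-1)N$. By \eqref{eqn:N}, this is at least $\gamma^2h>3\gamma h$. So every $\kappa$ occurring in the $i$th piece has $\kappa_r>3\gamma h$. By Proposition~\ref{prop:free}, that piece is zero if $t\geq1$, and it is $D(\Wedge^{i+r}V_1\otimes T_{u-r(d-1)})$ if $t=0$. Writing $i+r=rN-j$, we have $j\leq\Omega$, and the piece vanishes unless $j\geq0$.
\end{proof}

To handle the next differential, we introduce the spaces
\[
Z_{k,j}:=\big\{w\in\Wedge^kV_0\otimes\Wedge^{rN-j}V_1\otimes T_e\ :\ \partial_0Dw=0\big\}.
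\]
Here $j$ counts the factors of $V_1$ that are left out. We view elements of $T$ as polynomial functions on $Y^*$, and we write $\ev_y\in B^*$ for evaluation at $y\in Y^*$. Then $\Wedge^kV_0$ is the space of alternating polynomials in $\by=(y_1,\dots,y_k)\in(Y^*)^k$ that have degree $d$ in each $y_c$. We also have $\Wedge^{rN-j}V_1\cong\det V_1\otimes\Wedge^j(X^*\otimes B^*)$, and up to sign this turns contraction into wedge product. After trivializing $\det V_1$, we may thus regard $w$ as a polynomial map
\[
w(y;\by)\in\Wedge^j(X^*\otimes B^*)
\]
that has degree $e$ in $y$ and is alternating in $\by$. Up to sign, $D$ is the wedge product with $\theta(y):=(\xi_1\otimes\ev_y)\wedge\dots\wedge(\xi_r\otimes\ev_y)$, and $\partial_0$ sets $y_1=y$. So $w\in Z_{k,j}$ if and only if
\begin{equation}\label{eqn:theta}
\theta(y_c)\wedge w(y_c;\by)=0\qquad\text{for }1\leq c\leq k.
\end{equation}

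\begin{lemma}[General Points]\label{lem:points}
If $j+\ell\leq N$ and $k\geq j+\ell$, then $Z_{k,j}=0$.
\end{lemma}

\begin{proof}
Let $w\in Z_{k,j}$, and fix a general $\by$. Since $j+\ell\leq N$, the functionals $\ev_{y_1},\dots,\ev_{y_{j+\ell}}$ are linearly independent. Extend them to a basis of $B^*$. Together with the $\xi_i$, this gives a monomial basis of $\Wedge^j(X^*\otimes B^*)$. We expand $w(\,\cdot\,;\by)$ in this basis, with coefficients in $T_e$.

Say that a monomial \emph{involves} $c$ if it has a factor $\xi_i\otimes\ev_{y_c}$. The wedge product with $\theta(y_c)$ kills the monomials that involve $c$, and it sends the others to distinct monomials, up to sign. So by \eqref{eqn:theta}, the coefficient of any monomial that does not involve $c$ vanishes at $y_c$. A monomial has $j$ factors, and hence involves at most $j$ of the indices $1,\dots,j+\ell$. Each coefficient therefore vanishes at $\ell=\dim T_e$ general points, and is zero. As $\by$ was general, $w=0$.
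\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:end}]
Let $p\geq\pmax$. We use the spectral sequence of Remark~\ref{rmk:filter} for $\partial_1$, in a high $X$-degree. Its first page in residual degrees $m$ and $m+d$ is given by Lemma~\ref{lem:high}, and it lies in the part with $t=0$. The map $\partial_2$ raises $t$, so it induces zero. Since $H^0$ is a subspace of $F$, the differential on the first page is simply the restriction of $\partial_0$. Hence, in high $X$-degrees, $K_p(m)$ is a subquotient of
\begin{equation}\label{eqn:secondpage}
\bigoplus\Wedge^{i_2}V_2\otimes D(Z_{k,j}),\qquad\text{summed over }0\leq j\leq\Omega\text{ and }k+(rN-j-r)+i_2=p.
\end{equation}
By \eqref{eqn:N} we have $j+\ell\leq N$, so Lemma~\ref{lem:points} shows that a nonzero summand has $k\leq j+\ell-1$. For such a summand, \eqref{eqn:pmax} gives
\[
p\leq(j+\ell-1)+(rN-j-r)+\dim V_2=\pmax.
\]
Thus for $p>\pmax$, the space $K_p(m)$ vanishes in high $X$-degrees. It then has no highest weight vectors, and so it is zero.
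\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m=qd+b=q(d-1)+(b+q)$. If $m<d-1$, then $q=0$, and the claim is that $K_{p,0}(n,b;d)=0$ for $p\geq\dim S_b$. This is \cite[Theorem 3.a.1]{GreenI}. Otherwise, since $m\leq(b+q)d\leq d^2-d$, we have $\gamma\leq\binom{d^2+d}{d}$, and Theorem~\ref{thm:end} applies. If $b+q\leq d-2$, then $(r,e)=(q,b+q)$, and $\pmax$ is the upper bound in \eqref{eqn:range}. If $b+q=d-1$, then $(r,e)=(q+1,0)$, and the two agree because $\binom{n-q+d}{d}-\binom{n-q+d-1}{d-1}=\binom{n-q-1+d}{d}$.
\end{proof}

\section{The Last Syzygies in a Row}\label{sec:last}

In this section we prove Theorem~\ref{thm:last}. We begin with the borderline case of Lemma~\ref{lem:points}.

\begin{prop}\label{prop:border}
Suppose that $j\geq 0$ and $j+\ell\leq N$. There is an injection
\[
Z_{j+\ell-1,j}\hookrightarrow\det V_1\otimes\det T_e\otimes\Sym^j(X^*\otimes Y)\otimes\Sym^{\ell-1}T_{d-e},
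\]
which for $j=0$ is an isomorphism of $\GL(X)\times\GL(Y)$-representations.
\end{prop}

\begin{proof}
Let $k=j+\ell-1$ and $w\in Z_{k,j}$. For general $\by$, extend $\ev_{y_1},\dots,\ev_{y_k}$ to a basis of $B^*$, and expand $w$ as in the proof of Lemma~\ref{lem:points}. A monomial with nonzero coefficient must involve $j$ distinct indices, since otherwise its coefficient vanishes at $\ell$ general points. If these indices form the set $I\subseteq\{1,\dots,k\}$, then the coefficient vanishes at the $\ell-1$ points $y_c$ with $c\notin I$. It is thus a multiple of $g_I(y;\by)$, the determinant of the $\ell\times\ell$ matrix that evaluates a fixed basis of $T_e$ at $y$ and at these points. Therefore
\begin{equation}\label{eqn:expansion}
w(y;\by)=\sum_{|I|=j}\ \sum_{\sigma\colon I\to\{1,\dots,r\}}\varphi_{I,\sigma}(\by)\,g_I(y;\by)\bigwedge_{c\in I}(\xi_{\sigma(c)}\otimes\ev_{y_c})
\end{equation}
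for unique scalars $\varphi_{I,\sigma}(\by)$.

Consider the open set of $\by$ where the $k$ points impose independent conditions on $B$ and any $\ell-1$ of them impose independent conditions on $T_e$. On this set, the tensors multiplying the $\varphi_{I,\sigma}$ in \eqref{eqn:expansion} are linearly independent. They span a subbundle that contains $w$ generically, and hence everywhere. So the $\varphi_{I,\sigma}$ are regular there. By Lemma~\ref{lem:codim} below, the complement has codimension at least $2$, and so the $\varphi_{I,\sigma}$ are polynomials.

Let $I_0=\{1,\dots,j\}$. By the uniqueness in \eqref{eqn:expansion}, $\varphi_{I_0,\sigma}$ has degree $1$ in $y_c$ for $c\in I_0$, and degree $d-e$ in $y_c$ for $c\notin I_0$. Since $w$ is alternating, $\varphi_{I_0,\sigma}$ is symmetric in the pairs $(\sigma(c),y_c)$ with $c\in I_0$, and in the points $y_c$ with $c\notin I_0$. For the same reason, these coefficients determine all of the others. They define an element of $\Sym^j(X^*\otimes Y)\otimes\Sym^{\ell-1}T_{d-e}$, and this gives the injection.

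If $j=0$, then $g_\emptyset$ spans a copy of $\det T_e$ and vanishes when $y=y_c$. So $\varphi g_\emptyset$ satisfies \eqref{eqn:theta} for every $\varphi\in\Sym^{\ell-1}T_{d-e}$, and the injection is onto.
\end{proof}

\begin{lemma}\label{lem:codim}
Let $\dim Y\geq3$ and $k<\dim T_f$. The set of $\by\in(Y^*)^k$ that fail to impose independent conditions on $T_f$ has codimension at least $2$.
\end{lemma}

\begin{proof}
This set is a proper closed subset. Suppose that it contains a hypersurface. By symmetry, we may assume that the equation of the hypersurface involves $y_k$. Fix general points $y_1,\dots,y_{k-1}$, and let $L\subseteq T_f$ be the space of forms vanishing at them. Then $\dim L=\dim T_f-k+1\geq2$, and all members of $L$ vanish on a hypersurface in $Y^*$. So they have a common factor $g$ of some degree $f'$ with $0<f'<f$.

Say that $g$ vanishes at $k'$ of the $k-1$ points. Since the points are general, we have $k'\leq\dim T_{f'}-1$ and $\dim L\leq\dim T_{f-f'}-(k-1-k')$. It follows that $\dim T_f\leq\dim T_{f-f'}+\dim T_{f'}-1$. But if $v_1,v_2,v_3\in Y$ are linearly independent, then $v_1^{f'}T_{f-f'}$ and $v_2^{f-f'}T_{f'}$ meet in a line, and their sum does not contain $v_3^f$. This is a contradiction.
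\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:last}]
Write $K=K_{\pmax}(m)$, and let $K_\delta$ be its part of $X$-degree $\delta$. Define
\[
\Gamma:=\det V_1\otimes\det V_2\otimes\det X^*\otimes\det T_e\otimes\Sym^{\ell-1}T_{d-e}.
\]
We have $\det V_1\otimes\det V_2=\det V\otimes(\det T_d)^{-1}$, and $\det\Sym^f\CC^k$ is the $\binom{k+f-1}{k}$th power of $\det \CC^k$. Hence
\[
\Gamma=(\det X)^a\otimes(\det Y)^{a'}\otimes\bigoplus_\mu(\bS_\mu Y)^{\oplus c_\mu}.
\]
The $X$-degree of $\det V_1\otimes\det V_2$ is $ra+r$, so $a\geq N-1$, and $ra$ is high.

When $p=\pmax$, a nonzero summand of \eqref{eqn:secondpage} must have $i_2=\dim V_2$ and $k=j+\ell-1$. It then has $X$-degree $ra-j$. So $K_\delta=0$ for high $\delta$ unless $\delta=ra-j$ with $0\leq j\leq\Omega$. In that case, Proposition~\ref{prop:border} gives
\begin{equation}\label{eqn:upper}
\dim K_{ra-j}\leq\dim\Sym^j(X^*\otimes Y)\cdot\dim\Gamma\qquad\text{if $ra-j$ is high.}
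\end{equation}

We claim that $K_{ra}\cong\Gamma$. In $X$-degree $ra$, the summands in Lemma~\ref{lem:high} must have $j=0$ and must contain all of $\det V_2$. So in residual degrees at most $m+d$, each homological degree of the first page lies in a single step of the filtration. The later differentials into and out of residual degree $m$ therefore vanish. The first page is also zero in residual degree $m-d$, because $e<d$. Thus $K_{ra}=\det V_2\otimes D(Z_{\ell-1,0})$. The map $D$ is injective on $\det V_1\otimes T$, since $\theta(y)\neq0$ for $y\neq0$, and it twists the action by $\det X^*$. The claim now follows from Proposition~\ref{prop:border}.

Since $ra$ is the largest $X$-degree in $K$, every highest weight vector for $\GL(X)\times\GL(Y)$ in $K_{ra}$ is a highest weight vector for $\GL(U)$. These vectors generate a subrepresentation $K'\subseteq K$ of the form stated in the theorem. It remains to show that $K'=K$.

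Let $\lambda=(a^r,\bar\lambda)$ occur in $K'$, and let $0\leq j\leq\Omega$. By Theorem~\ref{thm:shape} and \eqref{eqn:N},
\[
a-\bar\lambda_1\geq N-1-(d+3)\gamma h\geq\Omega\geq j.
\]
The part of $\bS_\lambda U$ of $X$-degree $ra-j$ is $\bigoplus\bS_\kappa X\otimes\bS_{\lambda/\kappa}Y$, summed over $\kappa\subseteq(a^r)$ of size $ra-j$. Such a $\kappa$ is the complement in the rectangle of a rotated partition $\alpha$ of $j$, and $\kappa_r\geq a-j\geq\bar\lambda_1$. So the two pieces of $\lambda/\kappa$ share no row or column. It follows that $\bS_{\lambda/\kappa}Y=\bS_\alpha Y\otimes\bS_{\bar\lambda}Y$, while $\bS_\kappa X=(\det X)^a\otimes\bS_\alpha X^*$. Summing over $\alpha$ by the Cauchy formula, and then over $\lambda$, we obtain
\[
\dim K'_{ra-j}=\dim\Sym^j(X^*\otimes Y)\cdot\dim\Gamma.
\]
Comparing with \eqref{eqn:upper}, we see that $K/K'$ vanishes in every high $X$-degree. Every highest weight of $K$ has high $X$-degree, so $K=K'$.
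\end{proof}

\begin{example}\label{ex:linear}
Consider the linear strand of the Veronese ring for $d\geq3$. Here $m=d$ and $r=e=1$. Up to a power of the determinant, the last linear syzygies are
\[
\bigoplus_\mu\big(\bS_{(\binom{n+d-1}{n}-2,\ \mu)}U\big)^{\oplus c_\mu},\qquad\text{where}\quad\Sym^{n-1}(\Sym^{d-1}\CC^n)=\bigoplus_\mu(\bS_\mu\CC^n)^{\oplus c_\mu}.
\]
The case $n=2$ is far outside the range of Theorem~\ref{thm:last}. Even so, the formula then gives the single partition $\big(\binom{d+1}{2}-2,d-1,0\big)$, whose Schur functor has dimension $d^3(d^2-1)/8$. This is the value that Castryck, Cools, Demeyer, and Lemmens \cite{CCDL} conjectured for the Veronese surface.
\end{example}

\section{Cubics, Densities, and Bottom Rows}\label{sec:consequences}

We end with three corollaries. The first lists the cases where both ends of a row are now determined.

\begin{cor}\label{cor:cubic}
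Let $n\geq5d^2\binom{d^2+d}{d}^2$. Then Conjecture~\ref{conj:EL} holds for $q=1$ and every $d$, and it holds in full for $d=3$.
\end{cor}

\begin{proof}
Theorem~\ref{thm:main} gives the upper bound. For $q=0$ the lower bound is vacuous. For $q=1$ it says that $K_{p,1}(n,b;d)=0$ when $p\leq b$, which is \cite[Theorem 2.2]{GreenII}. For $d=3$ the only other case is $(q,b)=(2,0)$. There the lower bound says that $K_{p,2}(n,0;3)=0$ for $p\leq6$, which was proved by Vu \cite{Vu}.
\end{proof}

Following \cite{EY}, let $\rho_q$ denote the proportion of the columns of the Betti table that have a nonzero entry in row $q$. For the Veronese ring with $n\geq q\geq 1$ fixed, Theorem~\ref{thm:EL} shows that $\rho_q\to1$ as $d\to\infty$. We can now compute $\rho_q$ in the opposite limit.

\begin{cor}\label{cor:density}
Fix $1\leq q\leq d-1$. For the $d$th Veronese subring of $S$, we have
\[
\lim_{n\to\infty}n\rho_q=d\left\lfloor\frac{qd}{d-1}\right\rfloor.
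\]
\end{cor}

\begin{proof}
Let $m=qd$, so that $r=\lfloor qd/(d-1)\rfloor$. The lower bound in \eqref{eqn:range} does not depend on $n$. So by Theorems~\ref{thm:EL} and~\ref{thm:main}, row $q$ has $\pmax-O(1)\sim rn^{d-1}/(d-1)!$ nonzero entries. The Veronese ring is Cohen--Macaulay, so its table has $\binom{n+d}{d}-n\sim n^d/d!$ columns.
\end{proof}

Finally, duality turns the ends of the top rows into the beginnings of the bottom rows.

\begin{cor}\label{cor:dual}
Assume that $n\geq5d^2\gamma^2$. The least $p$ for which $K_p\big((n+1)(d-1)-m\big)\neq0$ is
\[
\binom{n-r+d}{d}-\binom{n-r+e}{e}-(n-r).
\]
\end{cor}

\begin{proof}
The forms $x_i^d$ are a regular sequence, so as in \cite{EEL} we may compute Koszul homology with $\overline S=S/(x_1^d,\dots,x_{n+1}^d)$ in place of $S$. This ring is Gorenstein of socle degree $(n+1)(d-1)$, and $P:=\dim\overline S_d=\binom{n+d}{d}-n-1$. Dualizing the Koszul complex gives $K_p((n+1)(d-1)-m)\cong K_{P-p}(m)^*$ as vector spaces. By Theorems~\ref{thm:end} and~\ref{thm:last}, the least $p$ is $P-\pmax$.
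\end{proof}

Our bound on $n$ is large because of the binomial coefficients in \eqref{eqn:cycle}, and Examples~\ref{ex:quadrics} and~\ref{ex:linear} suggest that it is far from necessary.

\begin{question}
Do Theorems~\ref{thm:end} and~\ref{thm:last} hold for all $n>r$? By the duality in the proof of Corollary~\ref{cor:dual}, a positive answer would also give the lower bound in Conjecture~\ref{conj:EL}.
\end{question}

\end{document}
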